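# Closed characteristics on compact star-shaped hypersurfaces in $\mathbf R^{2n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma\subset\mathbf R^{2n}$, $n\ge2$, be a compact star-shaped $C^2$ hypersurface. We prove that $\Sigma$ carries at least $n$ geometrically distinct closed characteristics whenever a single integer $k\ge n-1$ is missed by their Maslov-type index intervals. Degenerate orbits are allowed, and every convex or dynamically convex hypersurface satisfies this condition. If $\Sigma$ is nondegenerate, it carries at least $\min\{n,4\}$ closed characteristics, with no assumption on the indices. This proves the multiplicity conjecture for nondegenerate star-shaped hypersurfaces in $\mathbf R^6$ and $\mathbf R^8$. Finally, if the number of closed characteristics is finite, each nondegenerate one has positive mean index.

## 1. Introduction and main results

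### 1.1. Main results

Let $n\ge2$. Denote by $\mathcal H_{st}(2n)$ the set of compact $C^2$ hypersurfaces $\Sigma\subset\mathbf R^{2n}$ which every ray from the origin meets once and transversally. Let $H$ be the positively homogeneous function of degree two with $\Sigma=H^{-1}(1)$, and let $J$ be the standard symplectic matrix. A *closed characteristic* on $\Sigma$ is a solution $(\tau,x)$ of

$$\dot x=JH'(x),\qquad x(\mathbf R)\subset\Sigma,\qquad x(\tau)=x(0), \tag{1.1}$$

with minimal period $\tau>0$. We write $\tilde{\mathcal J}(\Sigma)$ for the set of closed characteristics, two being identified when they have the same image.

The iterate $x^m$ has a Maslov-type index $i(x,m)$ and a nullity $\nu(x,m)\ge1$, recalled in §1.2. Its *index interval* is

$$\mathcal I_m(x)=[\,i(x,m),\ i(x,m)+\nu(x,m)-1\,].$$

The *mean index* of $x$ is $\hat i(x)=\lim_m i(x,m)/m$. We call $\Sigma$ *nondegenerate* if $\nu(x,m)=1$ for all $x$ and $m$, and *dynamically convex* if $i(x,m)\ge n$ for all $x$ and $m$. Convex hypersurfaces with nonvanishing Gaussian curvature are dynamically convex [LZ, Corollaries 1.2 and 3.1].

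The multiplicity conjecture asserts that ${}^\#\tilde{\mathcal J}(\Sigma)\ge n$, the value attained by irrational ellipsoids. One closed characteristic was found by P. Rabinowitz [Ra] in 1978. In 2002, Y. Long and C. Zhu [LZ] obtained $[n/2]+1$ on convex hypersurfaces, and $n$ on nondegenerate convex ones. In 2024, E. Çineli, V. Ginzburg and B. Gürel [CGG1] obtained $n$ on all smooth dynamically convex hypersurfaces.

For nondegenerate star-shaped hypersurfaces, X. Hu and Y. Long [HL] found two closed characteristics. Larger bounds have required conditions on the indices or mean indices; see [GK], [DLLW], [DLLQW] and [FZ]. As recorded in the introduction of [CGG3], the existence of a third one was open in general.

Our first theorem replaces dynamical convexity, which excludes all indices below $n$, by the exclusion of one integer.

**Theorem 1.1.** *Let $\Sigma\in\mathcal H_{st}(2n)$. Suppose that some integer $k\ge n-1$ belongs to none of the intervals $\mathcal I_m(x)$. Then*

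$${}^\#\tilde{\mathcal J}(\Sigma)\ge n.$$

*If moreover $\tilde{\mathcal J}(\Sigma)$ is finite, it contains $n$ elements whose mean indices have pairwise irrational ratios. At least $n-1$ of them therefore have irrational mean index.*

Taking $k=n-1$ gives the bound $n$ for every convex or dynamically convex $C^2$ hypersurface. So Theorem 1.1 contains the multiplicity theorems of [LZ] and [CGG1].

The next theorem has no index hypothesis. On a nondegenerate $\Sigma$, call $x$ *even* or *odd* according to the parity of $i(x,1)-n$. Call $x^m$ *good* if $i(x,m)-i(x,1)$ is even.

**Theorem 1.2.** *Every nondegenerate $\Sigma\in\mathcal H_{st}(2n)$ satisfies*

$${}^\#\tilde{\mathcal J}(\Sigma)\ge\min\{n,4\}.$$

*More precisely, if $\Sigma$ is nondegenerate and ${}^\#\tilde{\mathcal J}(\Sigma)<n$, then all of the following hold:*

1. *there are at least two even and at least two odd closed characteristics;*
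2. *some odd closed characteristic has mean index in $(0,1)$;*
3. *every integer $k\ge0$ is the index of a good iterate.*

**Corollary 1.1.** *The multiplicity conjecture holds for all nondegenerate star-shaped $C^2$ hypersurfaces in $\mathbf R^6$ and in $\mathbf R^8$.*

**Theorem 1.3.** *Let $\Sigma\in\mathcal H_{st}(2n)$ and ${}^\#\tilde{\mathcal J}(\Sigma)<+\infty$. Then every closed characteristic with $\nu(x,1)=1$ has positive mean index.*

For smooth nondegenerate hypersurfaces, negative mean indices were excluded in [CGG2]. That zero mean indices cannot occur was conjectured by H. Duan, H. Liu, Y. Long and W. Wang, who proved it for nondegenerate hypersurfaces in $\mathbf R^6$ [DLLW]. Statement 2 of Theorem 1.2 is due to Z. Fan and Z. Zhao [FZ] under the additional assumption that all mean indices are positive.

We do not prove the multiplicity conjecture in full. In particular, the nondegenerate case with $n\ge5$ remains open when statements 1–3 all hold.

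### 1.2. Maslov-type indices

Let $\gamma_x$ be the fundamental solution of $\dot y=JH''(x)y$ on $[0,\tau]$. The matrix $\gamma_x(\tau)$ is the identity on the symplectic plane spanned by $x(0)$ and $\dot x(0)$. In the notation of [LZ, §1.2], we put

$$i(x,m)=i(\gamma_x,m),\qquad \nu(x,m)=\nu(\gamma_x,m)-1.$$

These are the indices used in [LZ]. The Hamiltonian there is homogeneous of degree between one and two. This replaces the identity on that plane by a shear, which keeps the index and lowers the nullity by one.

*From now on $\tilde{\mathcal J}(\Sigma)$ is finite*, since otherwise there is nothing to prove. Let $(\tau_j,x_j)$, $1\le j\le r$, be its elements, and set

$$\mu_j(m)=i(x_j,m)+1,\qquad \Delta_j=\hat i(x_j),\qquad \rho_j=\Delta_j/\tau_j,\qquad \mathcal S=\{m\tau_j\mid m\ge1,\ 1\le j\le r\}.$$

Fix an even integer $K>0$ divisible by the order of every eigenvalue of the matrices $\gamma_{x_j}(\tau_j)$ which is a root of unity. Then $\nu(x_j,m)=\nu(x_j,\gcd(m,K))$.

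Let $\chi(a)=2\lceil a\rceil-2a-1$. This function has period one, equals $1-2a$ on $(0,1)$, and equals $-1$ on $\mathbf Z$. By Theorem 5.1 in the Appendix,

$$\mu_j(m)=m\Delta_j+1-S_j+\sum_\alpha\chi(m\theta_{j,\alpha}). \tag{1.2}$$

Here the sum is finite, $\theta_{j,\alpha}\in(0,1)$, each $e^{2\pi\sqrt{-1}\theta_{j,\alpha}}$ is an eigenvalue of $\gamma_{x_j}(\tau_j)$, and $\Delta_j-2\sum_\alpha\theta_{j,\alpha}\in\mathbf Z$. The integer $S_j$ is at least $1$, and equals $1$ if $\nu(x_j,1)=1$.

We use (1.2) to define the integer $\mu_j(m)$ for all $m\in\mathbf Z$. Its parity depends only on that of $m$. For $m\ge1$,

$$\mu_j(m)+\mu_j(-m)\le0,\quad\text{with equality if $\Sigma$ is nondegenerate.} \tag{1.3}$$

Theorem 5.1 also gives, for $m\ge1$,

$$m\Delta_j-(n-1)\le\mu_j(m)\le\mu_j(m)+\nu(x_j,m)-1\le m\Delta_j+(n-1). \tag{1.4}$$

### 1.3. Variational setting

Let $E=H^{1/2}(S^1,\mathbf R^{2n})$, where $S^1=\mathbf R/\mathbf Z$, and write $z=\sum_k e^{2\pi ksJ}z_k$. For $b\in L^\infty(S^1)$ put

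$$Q(z)=\tfrac12\int_0^1\langle-J\dot z,z\rangle\,ds=\pi\sum_k k|z_k|^2,\qquad A_b(z)=Q(z)-\int_0^1b(s)H(z(s))\,ds.$$

Critical points of $A_b$ are the $1$-periodic solutions of $\dot z=bJH'(z)$. When $\int b>0$, a nonzero one exists exactly if $\int b\in\mathcal S$.

Let $\Lambda$ be a Lipschitz constant of $H'$. Split $E=E^-\oplus E_N\oplus E^+$ into the modes $k<-N$, $|k|\le N$ and $k>N$. If $2\pi(N+1)>\Lambda\|b\|_\infty$, then $A_b$ is uniformly concave along $E^-$ and uniformly convex along $E^+$. The saddle point reduction

$$a_b(v)=\min_{w^+\in E^+}\ \max_{w^-\in E^-}A_b(v+w^++w^-),\qquad v\in E_N,$$

is then attained at a unique saddle point. It is $C^1$ and positively homogeneous of degree two, and its critical points correspond to those of $A_b$. Define

$$X(b)=\{v\in E_N\mid \|v\|_{L^2}=1,\ a_b(v)<0\}.$$

This set increases with $b$.

For a constant $b=t>0$ we write $X_t$ or $X_{t,N}$, and we always require $N\ge\Lambda(t+1)$. Such a pair $(t,N)$ is called *admissible*. The circle acts on $X_t$ by translation of $s$.

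Homological degrees are normalized by subtracting $2nN+n-1$. For $t\notin\mathcal S$ and a field $\mathbf F$, let

$$P_t(q)=\sum_d\dim\tilde H_{d+2nN+n-1}(X_t;\mathbf F)\,q^d.$$

### 1.4. Main ideas and plan of the proofs

The numbers $P_t(1)$ are bounded. Over $\mathbf F_p$, the Smith inequality says that they do not decrease when $t$ is replaced by $pt$. Hence they are maximal on arbitrarily long intervals. This step is taken from [CGG1] and [CGG2], which work with symplectic homology and build on [Sh] and [GS]. We prove it in the elementary setting of §1.3, which is in the spirit of [Gi] and needs only $C^2$ regularity.

The new point is to use the *equality case* of the Smith inequality together with the circle action. On these intervals the degree one operator of the circle action vanishes, and this determines every boundary map. Each critical class of degree $d$ replaces a homology class of degree $d-1$ by one of degree $d+1$.

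The common index jump carries this information back to low iterates. The result is that the Morse type numbers satisfy $M_d\le M_{d+2}$, with equality for $d\ge n$. All three theorems come from this structure.

Section 2 studies the homology of $X_t$. Section 3 determines the form of the Morse series. Section 4 proves the main results. The Appendix states the results we quote.

## 2. The homology of the sublevel sets

### 2.1. Deformation and vanishing

**Lemma 2.1.** (i) *Suppose that $b'-b$ is bounded below by a positive constant, that $\int b>0$, and that $[\int b,\int b']\cap\mathcal S=\emptyset$. Then $X(b)\subset X(b')$ is a homotopy equivalence.*

(ii) *Let $Z_0$ be the unit sphere of the modes $-N\le k\le0$. For $0<t<\min\mathcal S$, the inclusion $Z_0\subset X_t$ is a homology isomorphism. In particular $P_t=q^n$.*

*Proof.* (i) Put $b_\delta=b+\delta(b'-b)$. If $z$ is the saddle point over $v\ne0$, then

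$$\partial_\delta a_{b_\delta}(v)=-\int(b'-b)H(z)<0.$$

So the equation $a_{b_\delta}(v)=0$ defines a $C^1$ function $\delta(v)$ near the compact part $\{a_{b'}\le0\le a_b\}$ of the sphere. The sets $X(b_\delta)$ are its strict sublevel sets.

At a critical point of this function, $\nabla a_{b_\delta}(v)$ is a multiple of $v$. It vanishes by Euler's identity, because $a_{b_\delta}(v)=0$. The hypothesis excludes this, and the usual deformation lemma applies.

(ii) Taking $w^+=0$ shows that $Z_0\subset X_t$. Choose small $t<t'$ and $c\in(0,\pi)$ with $tH\le c|z|^2\le t'H$. The subset $\{\sum_k(\pi k-c)|v_k|^2<0\}$ of the sphere lies between $X_t$ and $X_{t'}$, and it deformation retracts to $Z_0$. Since $X_t\subset X_{t'}$ is a homotopy equivalence, $H_*(Z_0)\to H_*(X_t)$ is both injective and surjective. The other values of $t$ follow from (i). ∎

The next lemma is the counterpart of the uniform vanishing theorem of [GS].

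**Lemma 2.2.** *There is $C_0=C_0(\Sigma)>0$ such that $X_t\subset X_{t'}$ induces zero in reduced homology whenever $t,t'\notin\mathcal S$, $t'\ge t+C_0$, and $(t',N)$ is admissible.*

*Proof.* Put $b=2t\,1_{[0,1/2]}$ and $b'=b+2(t'-t)1_{[1/2,1]}$. Fix a smooth loop $\zeta$ supported in $(1/2,1)$ with $Q(\zeta)=1$. For $y\in E$ and $z=y+\lambda\zeta$,

$$Q(z)=Q(y)+\lambda\int\langle-J\dot\zeta,z\rangle-\lambda^2\le Q(y)+\tfrac12\|\dot\zeta\|_{L^2}^2\int_{1/2}^1|z|^2-\tfrac12\lambda^2 .$$

Choose $C_0$ with $4C_0H(z)\ge\|\dot\zeta\|_{L^2}^2|z|^2$ on $\mathbf R^{2n}$. Since $z=y$ on the support of $b$,

$$A_{b'}(y+\lambda\zeta)\le A_b(y)-\tfrac12\lambda^2\qquad\text{for all }y\in E.$$

Taking the minimax gives $a_{b'}(v+\lambda\zeta_N)\le a_b(v)-\lambda^2/2$, where $\zeta_N$ is the projection of $\zeta$ to $E_N$. Hence the normalized segments $(1-\lambda)v+\lambda\zeta_N$, $0\le\lambda\le1$, contract $X(b)$ inside $X(b')$.

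Now join $(b,b')$ linearly to the pair of constants $(t,t')$. This gives pairs $b_\lambda\le b'_\lambda$ with integrals $t$ and $t'$. Fix a small $\eta>0$. For nearby $\lambda$ and $\lambda_1$, both inclusions

$$X(b_\lambda)\subset X(b_{\lambda_1}+\eta)\supset X(b_{\lambda_1})$$

are homotopy equivalences by Lemma 2.1(i). The same holds for $b'$, and all inclusions commute. So the vanishing of $\tilde H_*(X(b_\lambda))\to\tilde H_*(X(b'_\lambda))$ does not depend on $\lambda$. ∎

### 2.2. Critical groups

On the homology of an $S^1$-space or pair, let $\beta$ be the degree one operator which sends $c$ to the image of $[S^1]\times c$ under the action. It commutes up to sign with the maps in the exact sequence of an invariant pair. For $t\in\mathcal S$, the symbols $t\pm$ denote values slightly above and below $t$.

The following is the Gromoll–Meyer theory [GM] in our setting; compare [LLW, §4].

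**Lemma 2.3.** *There are constants $B,p_0$ and polynomials $c_j(m)$ in $q$ with the following properties. The polynomial $c_j(m)$ has nonnegative integer coefficients, has degree at most $\nu(x_j,m)-1$, and depends only on $j$ and $\gcd(m,K)$. Put*

$$v_j(m)=q^{\mu_j(m)}c_j(m).$$

*For $t\in\mathcal S$, the group $H_*(X_{t+},X_{t-};\mathbf F)$ is a direct sum of $\beta$-invariant subspaces $L_{j,m}$, one for each pair with $m\tau_j=t$, and:*

(i) *$L_{j,m}$ has dimension at most $B$ and Euler characteristic zero.*

(ii) *Let $\mathbf F=\mathbf Q$, or $\mathbf F=\mathbf F_p$ with $p\ge p_0$ and $p\nmid m$. Then $L_{j,m}=V\oplus\beta V$, where $V$ has Poincaré polynomial $v_j(m)$ and $\ker\beta=\beta V$. Over $\mathbf Q$, the corresponding summand of the $S^1$-equivariant homology is $V$.*

(iii) *If $\nu(x_j,m)=1$, then $c_j(m)$ is $1$ or $0$ according as $\mu_j(m)-\mu_j(1)$ is even or odd.*

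*Proof.* Define $\varphi$ by $a_{\varphi(v)}(v)=0$. As in Lemma 2.1, the sets $X_t$ are its strict sublevel sets. Its critical set at level $t$ consists of one circle, with isotropy group $\mathbf Z_m$, for each pair with $m\tau_j=t$.

The saddle point depends continuously on $(t,v)$ in $H^1$. Near a critical circle it therefore avoids the origin, so $\varphi$ is $C^2$ there. On the circle, the Hessian of $\varphi$ is a positive multiple of $a_t''$ restricted to the sphere.

By Theorem 5.2, on a slice transversal to the circle, $\varphi$ has an isolated critical point of normalized index $\mu_j(m)$ and nullity $\nu(x_j,m)-1$. Its critical group $C_{j,m}$ is a $\mathbf Z_m$-module concentrated in the degrees from $\mu_j(m)$ to $\mu_j(m)+\nu(x_j,m)-1$.

The summand $L_{j,m}$ is the homology of $S^1\times_{\mathbf Z_m}(W,W^-)$, where $(W,W^-)$ is an invariant Gromoll–Meyer pair in the slice. By the Wang sequence it has Euler characteristic zero and dimension at most $2\dim C_{j,m}$. If $m$ is invertible in $\mathbf F$, the transfer identifies it with $H_*(S^1)\otimes V$, where $V=C_{j,m}^{\mathbf Z_m}$. This gives the form stated in (ii).

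To compare the groups $C_{j,m}$ we apply the splitting lemma [Ch, §I.5] twice.

First replace $N$ by $N+1$. Along the two new modes, the new function has a nondegenerate critical point of index $2n$, and the critical value is the old function. The circle preserves the orientation of the new negative mode. So the normalized module $C_{j,m}$ does not depend on $N$.

Next let $m_0=\gcd(m,K)$ and $l=m/m_0$. The fixed set of $\mathbf Z_l$ in the slice is a slice for $x_j^{m_0}$, with $[N/l]$ in place of $N$. On it, $\varphi$ is $l$ times the corresponding function. The Hessian is nondegenerate in the normal directions, because $\nu(x_j,m)=\nu(x_j,m_0)$. Thus $C_{j,m}$ is $C_{j,m_0}$ shifted by $\mu_j(m)-\mu_j(m_0)$.

The generator of $\mathbf Z_m$ acts as the generator of $\mathbf Z_{m_0}$, multiplied by its determinant on the negative normal space. It fixes no nonzero vector of that space, so the determinant is $(-1)^{\mu_j(m)-\mu_j(m_0)}$. This equals $1$, since $m\equiv m_0\pmod 2$. The same computation with $1$ in place of $m_0$ proves (iii).

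We are left with finitely many critical groups $C_{j,m_0}$, each finitely generated over $\mathbf Z$. This gives $B$. Take $p_0$ larger than $K$ and than all their torsion primes, and define $c_j(m)$ over $\mathbf Q$. ∎

We call $x_j$ *visible* if $c_j(m)\ne0$ for some $m$.

**Lemma 2.4.** *There is $B_1$, independent of $\mathbf F$, $t$ and $N$, such that $P_t(1)\le B_1$. Also $P_t(-1)=(-1)^n$.*

*Suppose that $t>C_0+1$ and that Lemma 2.3(ii) applies to all pairs with $t-C_0-1<m\tau_j<t$. Then every exponent of $P_t$ is an exponent of $(1+q)v_j(m)$ for one of these pairs.*

*Proof.* For $t>C_0+1$, choose $t'\in(t-C_0-1,t-C_0)\setminus\mathcal S$. By Lemma 2.2, $\tilde H_*(X_t)$ injects into $H_*(X_t,X_{t'})$. The number of pairs with $t'<m\tau_j<t$ is uniformly bounded, so Lemma 2.3 gives the bound and the last assertion. The bound for $t\le C_0+1$ and the value at $-1$ follow from Lemmas 2.1(ii) and 2.3(i). ∎

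### 2.3. The equality case of the Smith inequality

For a prime $p$, let $D_p$ be the maximum of $P_t(1)$ over $\mathbf F_p$, taken over all admissible $(t,N)$ with $t\notin\mathcal S$.

**Theorem 2.1.** *Let $\ell>0$, let $p$ be a sufficiently large prime, and let $\mathbf F=\mathbf F_p$. There are an interval $I\subset(0,+\infty)$ of length $\ell$ and an integer $N$, admissible on $I$, with the following property. For $t\in I\setminus\mathcal S$,*

$$P_t(1)=D_p,\qquad P_t=\sum_\rho P_t^\rho,$$

*where $\rho$ runs over the distinct values $\rho_j$ of the visible orbits. The $P^\rho_t$ have nonnegative coefficients and satisfy:*

(i) *Every exponent of $P_t^\rho$ is an exponent of some $(1+q)v_j(m)$ with $\rho_j=\rho$ and $t-C_0-1<m\tau_j<t$. In particular it lies within $C_1=n+(C_0+1)\max_j|\rho_j|$ of $\rho t$.*

(ii) *For $t<t'$ in $I\setminus\mathcal S$,*

$$P^\rho_{t'}-P^\rho_t=(q-q^{-1})\sum_{\rho_j=\rho,\ \ t<m\tau_j<t'}v_j(m). \tag{2.1}$$

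*Proof.* **Step 1.** *Long intervals of equality.* The substitution $v(s)\mapsto v(ps)$ multiplies $Q$ by $p$. By uniqueness of the saddle point, it identifies $X_{t,N}$ with the fixed set of $\mathbf Z_p$ in $X_{pt,pN}$. Note that $(pt,pN)$ is admissible if $(t,N)$ is, and that $pt\notin\mathcal S$ implies $t\notin\mathcal S$.

By Lemma 2.1, the maximum $D_p$ is attained for some $N_0$ on an open interval $I_0$ disjoint from $\mathcal S$. Apply the Smith inequality (Theorem 5.3) inductively. For $e\ge1$, $N=p^eN_0$ and $t\in p^eI_0\setminus\mathcal S$, both $X_t$ and its fixed set have reduced homology of dimension $D_p$. So equality holds in Theorem 5.3 for $X_t$.

**Step 2.** *For these $t$, the operator $\beta$ vanishes on $H_*(X_t)$.* Consider

$$\pi:\ X_t\simeq X_t\times ES^1\longrightarrow (X_t\times ES^1)/\mathbf Z_p .$$

By the equality case of Theorem 5.3, $\pi_*$ is injective. The circle $S^1/\mathbf Z_p$ acts on the target; let $\beta'$ be its operator. The map $\pi$ is equivariant along the homomorphism $S^1\to S^1/\mathbf Z_p$, which has degree $p$. Hence $\pi_*\beta=p\beta'\pi_*=0$, and so $\beta=0$.

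**Step 3.** *Crossing a critical level.* Let $t\in p^eI_0\cap\mathcal S$ with $t\notin p\mathcal S$, and assume $p\ge p_0$. All pairs with $m\tau_j=t$ have $p\nmid m$. Therefore $H_*(X_{t+},X_{t-})=V\oplus\beta V$, where $V$ has Poincaré polynomial $\sum_{m\tau_j=t}v_j(m)$. In the exact sequence

$$H_*(X_{t+})\xrightarrow{\ \iota\ }H_*(X_{t+},X_{t-})\xrightarrow{\ \partial\ }H_{*-1}(X_{t-}),$$

Step 2 gives $\beta\iota=0$ and $\partial\beta=0$. Thus

$$\operatorname{im}\iota\subset\ker\beta=\beta V\subset\ker\partial=\operatorname{im}\iota .$$

So $\operatorname{im}\iota=\beta V$, and $\partial$ is injective on $V$. This means that

$$P_{t+}-P_{t-}=(q-q^{-1})\sum_{m\tau_j=t}v_j(m). \tag{2.2}$$

**Step 4.** *Choice of $I$.* An open interval of length $p\min_j\tau_j$ contains at most $r$ points of $p\mathcal S$. So for large $p$ and all large $e$, the interval $p^eI_0$ contains an interval of length $\ell+C_0+1$ disjoint from $p\mathcal S$. Let $I$ be its right part of length $\ell$. Then (2.2) and the last assertion of Lemma 2.4 apply throughout $I$.

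If $e$ is large enough, the $C_1$-neighborhoods of the intervals $\rho I$ are disjoint for different $\rho$. Let $P_t^\rho$ be the part of $P_t$ with exponents in the neighborhood of $\rho I$. By (1.4), this gives (i), and (2.2) splits into the identities (2.1). ∎

## 3. The common index jump and the Morse series

**Lemma 3.1.** *Every visible $x_j$ has $\Delta_j>0$.*

*Proof.* Suppose $x_j$ is visible and $\rho=\rho_j\le0$. Take $I$ from Theorem 2.1, and $t<t'$ in $I\setminus\mathcal S$ with $t'-t\ge\ell/2$. By (2.1), the number $D=P_t^\rho(1)\le B_1$ is constant on $I$.

Among any $K$ consecutive values of $m$, one has $v_j(m)\ne0$. Differentiating (2.1) at $q=1$ therefore gives

$$(P^\rho_{t'})'(1)-(P^\rho_t)'(1)\ge\frac{\ell}{K\tau_j}-2 .$$

By Theorem 2.1(i), the left side is at most $\rho(t'-t)D+2C_1D\le2C_1B_1$. The constants $B_1$ and $C_1$ do not depend on $p$ or $\ell$, so this fails for large $\ell$. ∎

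We need the following form of the common index jump theorem of [LZ]. A subset of $\mathbf R$ is *relatively dense* if it meets every interval of some fixed length.

**Lemma 3.2.** *Let $L,\varepsilon>0$. For all $T$ in a relatively dense set there are integers $k_j\in K\mathbf Z$ and even integers $d_j$ such that*

$$|k_j\tau_j-T|<\varepsilon,\qquad |k_j\Delta_j-d_j|<1,\qquad|\rho_jT-d_j|<1,$$

$$\mu_j(k_j+l)=d_j+\mu_j(l)\qquad\text{for }0<|l|\tau_j\le L+1. \tag{3.1}$$

*In particular $d_j$ depends only on $\rho_j$.*

*Proof.* For $\delta>0$, consider the $T$ for which all the numbers $T/(K\tau_j)$ and $T\theta_{j,\alpha}/\tau_j$ lie within $\delta$ of integers. They form a relatively dense set, since a linear flow on a torus is uniformly recurrent.

Let $k_j$ be the multiple of $K$ nearest to $T/\tau_j$. Then $k_j\theta_{j,\alpha}$ differs from an integer by some $\eta_{j,\alpha}=O(\delta)$, and $\eta_{j,\alpha}=0$ if $\theta_{j,\alpha}$ is rational. Put $d_j=k_j\Delta_j-2\sum_\alpha\eta_{j,\alpha}$. This is an even integer, because $k_j$ is even and $\Delta_j-2\sum_\alpha\theta_{j,\alpha}\in\mathbf Z$.

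For small $\delta$ and $l$ as in (3.1), we have $\chi((k_j+l)\theta_{j,\alpha})=\chi(l\theta_{j,\alpha})-2\eta_{j,\alpha}$. Now (1.2) gives (3.1), and the three estimates hold for small $\delta$. ∎

For $m\ge1$ put $v_j(-m)=q^{\mu_j(-m)}c_j(m)$. Define the Morse series and its reflection by

$$R=\sum_j\sum_{m\ge1}v_j(m)=\sum_dM_dq^d,\qquad \tilde R=\sum_j\sum_{m\ge1}v_j(-m).$$

By Lemma 3.1, these are formal Laurent series in $q$ and in $q^{-1}$ respectively.

**Theorem 3.1.** *The series*

$$P=(q^{-1}-q)R,\qquad \tilde P=(q-q^{-1})\tilde R$$

*are Laurent polynomials with nonnegative coefficients, and they have the following properties.*

(i) *$P(-1)=(-1)^n$, and all exponents of $P$ are at most $n$.*

(ii) *There are integers $e_j\equiv\mu_j(K)\pmod2$ such that*

$$P-\tilde P=(q-q^{-1})\sum_jq^{e_j}c_j(K). \tag{3.2}$$

(iii) *Suppose $P=q^e$. Then $\tilde P=q^{\tilde e}$ for some $\tilde e$, and all visible orbits have the same $\rho_j$. The pairs $(j,m)$ with $m\ge1$ and $v_j(m)\ne0$ have distinct periods $m\tau_j$. The $h$-th of them, in order of increasing period, satisfies*

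$$v_j(m)=q^{e-1+2h},\qquad v_j(-m)=q^{\tilde e+1-2h}. \tag{3.3}$$

Since $R=qP/(1-q^2)$, the theorem shows that $M_d\le M_{d+2}$, with equality for $d\ge n$.

*Proof.* Fix a large $L$. Choose $\varepsilon<1$ smaller than half the distance between any two distinct points of $\{0\}\cup(\mathcal S\cap[0,L+1])$. Take $\ell$ so large that every interval of length $\ell$ contains $[T-L,T+L]$ for some $T$ as in Lemma 3.2. For any sufficiently large $p$, take $I$ from Theorem 2.1 and such a $T$ in $I$.

Write $d_\rho$ for the common value of the $d_j$ with $\rho_j=\rho$. Since $K$ divides $k_j$, (3.1) gives

$$v_j(k_j+l)=q^{d_j}v_j(l)\qquad\text{for }0<|l|\tau_j\le L+1. \tag{3.4}$$

The iterates with period in $[T-\varepsilon,T+\varepsilon]$ are exactly the $x_j^{k_j}$. Put

$$P^\rho_\pm=q^{-d_\rho}P^\rho_{T\pm\varepsilon}.$$

Let $R^\rho$ and $\tilde R^\rho$ be the parts of $R$ and $\tilde R$ coming from the orbits with $\rho_j=\rho$. Below, $C_2$ denotes a constant independent of $L$ and $p$. By Theorem 2.1(i), the exponents of $P_\pm^\rho$ lie in $[-C_2,C_2]$.

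Apply (2.1) between $T+\varepsilon$ and a point $t'\in(T+L-1,T+L)\setminus\mathcal S$. By (3.4),

$$q^{-d_\rho}P_{t'}^\rho-P_+^\rho=(q-q^{-1})\sum_{\rho_j=\rho,\ l\ge1,\ (k_j+l)\tau_j<t'}v_j(l).$$

The first term on the left has only exponents at least $\rho L-C_2$. The same is true of the terms of $(q-q^{-1})R^\rho$ missing on the right. Hence $(q^{-1}-q)R^\rho$ agrees with $P_+^\rho$ in all exponents below $\rho L-C_2$.

Since $\rho>0$ and $L$ is arbitrary, $(q^{-1}-q)R^\rho$ has no exponent above $C_2$. It therefore equals $P_+^\rho$ once $L$ is large. The same argument on the left of $T$ gives $(q-q^{-1})\tilde R^\rho=P_-^\rho$. Thus

$$P=\sum_\rho P_+^\rho,\qquad\tilde P=\sum_\rho P_-^\rho,\qquad P(1)=\tilde P(1)=D_p\quad\text{for all large }p. \tag{3.5}$$

(i) The $d_\rho$ are even, so $P(-1)=P_{T+\varepsilon}(-1)=(-1)^n$. By Theorem 2.1(i) and (1.4), every exponent of $P_{T+\varepsilon}^\rho$ is at most $k_j\Delta_j+n<d_\rho+n+1$ for some $j$ with $\rho_j=\rho$.

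(ii) Apply (2.1) between $T-\varepsilon$ and $T+\varepsilon$, and put $e_j=\mu_j(k_j)-d_j$.

(iii) By (3.5), $\tilde P$ is a monomial, only one $R^\rho$ is nonzero, and $D_p=1$ for all large $p$. Given $t\in\mathcal S$, take a large $p$ dividing none of the $m$ with $m\tau_j=t$. Over $\mathbf F_p$, the group $H_*(X_{t+},X_{t-})$ has dimension at most $2D_p=2$. By Lemma 2.3(ii), at most one pair of period $t$ has $v_j(m)\ne0$, and this $v_j(m)$ is a monomial with coefficient one.

On $I$, each $P_t$ is a monomial. By (2.1), crossing an iterate with $v_j(m)=q^d$ changes it from $q^{d-1}$ to $q^{d+1}$. By the choice of $\varepsilon$, moving from $T+\varepsilon$ to the right we meet the iterates $x_j^{k_j+m}$ in the order of the periods $m\tau_j$. Moving from $T-\varepsilon$ to the left we meet the $x_j^{k_j-m}$ in the same order. With (3.4), this proves (3.3) for the pairs with $m\tau_j\le L-1$, and $L$ is arbitrary. ∎

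We also need the equivariant Morse inequalities, which go back to C. Viterbo [Vi].

**Lemma 3.3.** *There is a formal Laurent series $U=\sum_dU_dq^d$ with nonnegative coefficients such that*

$$R=\frac{q^{n+1}}{1-q^2}+(1+q)U. \tag{3.6}$$

*Proof.* Work over $\mathbf Q$ and fix a normalized degree $d_0$. By Lemma 3.1 and (1.4), for large $t$ all $v_j(m)$ with $m\tau_j>t-C_0-1$ have exponents above $d_0$. By Lemma 2.4, $\tilde H_*(X_t)$ then vanishes in degrees at most $d_0$.

Let $*\in Z_0$ be a constant loop, which is a fixed point of the circle. Then $H^{S^1}_*(X_t,*)$ vanishes in these degrees too, so $H_d^{S^1}(X_t,Z_0)\cong H_{d-1}^{S^1}(Z_0,*)$ for $d\le d_0$. The sphere $Z_0$ has normalized dimension $n$. Hence, up to degree $d_0$, the Poincaré series of $H_*^{S^1}(X_t,Z_0)$ is $q^{n+1}/(1-q^2)$.

By Lemmas 2.1(ii) and 2.3(ii), the Morse inequalities for the filtration by the critical levels give (3.6) up to degree $d_0$. ∎

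## 4. Proof of the main results

**Proof of Theorem 1.3.** If $\nu(x_j,1)=1$, then $c_j(1)=1$ by Lemma 2.3(iii). So $x_j$ is visible, and Lemma 3.1 applies. ∎

**Proof of Theorem 1.1.** Put $d=k+1\ge n$. The exponents of $v_j(m)$ lie in $\mathcal I_m(x_j)+1$, so $M_d=0$. By (3.6), this forces $d\equiv n\pmod2$.

*Claim 1. $P=q^n$.*

Since $R=qP/(1-q^2)$, the number $M_d$ is the sum of the coefficients of $P$ at $d-1,d-3,\dots$. All exponents of $P$ are at most $n$, so $P$ has no exponent of the parity of $n-1$. Hence $P(1)=|P(-1)|=1$, and $P=q^e$ with $e\equiv n\pmod2$.

The series $(1+q)U=(q^{e+1}-q^{n+1})/(1-q^2)$ then has exponents of only one parity. As $U$ has nonnegative coefficients, $U=0$ and $e=n$.

*Claim 2. $\tilde P=q^{\tilde e}$ with $\tilde e\le-n$.*

As in [CGG1], we reflect an iterate about the index jump. Choose $h\ge1$ with $n-1+2h=d+1$, and let $(j,m)$ be the $h$-th pair in Theorem 3.1(iii). Then $v_j(m)=q^{d+1}$.

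The interval $\mathcal I_m(x_j)+1$ contains $d+1$ but not $d$, so its left endpoint is $\mu_j(m)=d+1$. Consequently $c_j(m)=1$. By (3.3) and (1.3),

$$\tilde e+1-2h=\mu_j(-m)\le-\mu_j(m)=-(n-1+2h),$$

which is the claim.

Now differentiate (3.2) at $q=1$. This gives

$$\sum_jc_j(K)\big|_{q=1}=\frac{n-\tilde e}2\ge n .$$

Each summand is $0$ or $1$ by (3.3). So at least $n$ of the $x_j$ have $c_j(K)\ne0$.

Suppose two of these had a rational ratio of periods. They would then have iterates of equal period with both multiplicities divisible by $K$, contrary to Theorem 3.1(iii). Their values $\rho_j>0$ coincide, so the ratios of their mean indices are irrational as well. ∎

For the rest of this section $\Sigma$ is nondegenerate. Then $v_j(m)=q^{\mu_j(m)}$ for good iterates, and $v_j(m)=0$ otherwise. All $\Delta_j$ are positive and all $\theta_{j,\alpha}$ are irrational. For each $j$, either all iterates are good or exactly the odd ones are. We put $g_j=1$ in the first case and $g_j=2$ in the second.

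Say that $x_j$ has *type* $\sigma=0$ if it is even, and type $\sigma=1$ if it is odd. Let $r_\sigma$ be the number of orbits of type $\sigma$, and let $r'_\sigma$ be the number of those with $g_j=1$.

Write $P=P^{(0)}+P^{(1)}$, where the exponents of $P^{(\sigma)}$ are congruent to $n+\sigma$ modulo two. The orbits of type $\sigma$ contribute exactly $qP^{(\sigma)}/(1-q^2)$ to $R$. So every large $d\equiv n+1+\sigma\pmod 2$ is the value of $\mu_j(m)$ for exactly

$$D^{(\sigma)}:=P^{(\sigma)}(1)$$

good iterates. Counting these iterates with (1.4), and using $P(-1)=(-1)^n$, we obtain

$$D^{(\sigma)}=\sum_{x_j\text{ of type }\sigma}\frac2{g_j\Delta_j},\qquad D^{(0)}-D^{(1)}=1. \tag{4.1}$$

**Lemma 4.1.** *If $x_j$ is the only closed characteristic of type $\sigma$, then $\mu_j(m)=m\Delta_j$ for all good iterates. In particular $\Delta_j\ge1$ and $D^{(\sigma)}=1$.*

*Proof.* Drop the subscript $j$. Let $\theta=(\theta_\alpha)$, viewed as a point of a torus, and put $f(\xi)=\sum_\alpha\chi(\xi_\alpha)$. Then (1.2) reads

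$$\mu(m)=m\Delta+f(m\theta).$$

We may assume that the sum is not empty. We call $m$ good if $x^m$ is good.

Let $\Gamma$ be the closed subgroup generated by $g\theta$. Each $\theta_\alpha$ is irrational, so no coordinate is constant on the identity component of $\Gamma$. Choose an integer vector $w$ tangent to $\Gamma$ with all $w_\alpha\ne0$. Fix a good $m_0$, and put

$$F(u)=f(m_0\theta+uw).$$

This function has period one and mean value zero, and it is continuous at $u=0$. Outside finitely many points of a period it is affine, with a fixed slope. Its jumps are even integers. It suffices to show that all jumps are zero, for then the slope vanishes and $f(m_0\theta)=F(0)=0$.

Let $u_0$ satisfy $m_0\theta_\alpha+u_0w_\alpha\in\mathbf Z$ for some $\alpha$, and put $\xi=m_0\theta+u_0w$.

*Claim. $f$ is continuous at $\xi+l\theta$ for every integer $l\ne0$.*

Otherwise $(m_0+l)\theta_{\alpha'}+u_0w_{\alpha'}\in\mathbf Z$ for some $\alpha'$. Eliminating $u_0$ gives

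$$m_0w_{\alpha'}\theta_\alpha-(m_0+l)w_\alpha\theta_{\alpha'}\in\mathbf Z .$$

This character is trivial on $\Gamma$, so its differential vanishes on $w$. That means $l\,w_\alpha w_{\alpha'}=0$, a contradiction which proves the claim.

The points $m\theta$ with $m$ good and large are dense in $m_0\theta+\Gamma$. Take a small $\delta>0$, and large good $m_\pm$ with $m_\pm\theta$ within $\delta/2$ of $\xi\pm\delta w$ in each coordinate. For $l\in g\mathbf Z$ with $|l|\le2n/\Delta$, consider the even integers

$$\kappa_l=\mu(m_++l)-\mu(m_-+l).$$

If $\delta$ is small, the claim shows that those with $l\ne0$ lie within $1/2$ of $(m_+-m_-)\Delta$. Likewise $\kappa_0$ lies within $1/2$ of $(m_+-m_-)\Delta+F(u_0+)-F(u_0-)$. Hence the even integer

$$\kappa=\kappa_0-\big(F(u_0+)-F(u_0-)\big)$$

lies within $1/2$ of $(m_+-m_-)\Delta$, and $\kappa_l=\kappa$ for $l\ne0$.

Put $d=\mu(m_+)$. By (1.4), the good $m$ with $\mu(m)=d$ have the form $m_++l$ with $l$ in the above range. Those with $\mu(m)=d-\kappa$ have the form $m_-+l$ with $l$ in the same range. Both sets have exactly $D^{(\sigma)}$ elements.

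A nonzero $l$ occurs in the first set if and only if it occurs in the second. The value $l=0$ occurs in the first, so it also occurs in the second. Thus $\kappa_0=\kappa$, and the jump at $u_0$ is zero.

Finally, $\Delta=\mu(1)$ is a positive integer. The values $\mu(m)=m\Delta$ are distinct, so $D^{(\sigma)}=1$. ∎

**Proof of Theorem 1.2.** By (1.3), $\tilde R(q)=R(q^{-1})$, and hence $\tilde P(q)=P(q^{-1})$. Also $c_j(K)=1$ if $g_j=1$, and $c_j(K)=0$ if $g_j=2$. Separate (3.2) according to the parity of the exponents and differentiate at $q=1$. This gives

$$(P^{(\sigma)})'(1)=r'_\sigma. \tag{4.2}$$

Since $P(-1)=(-1)^n$, the quotient $G=(P-q^n)/(1+q)$ is a Laurent polynomial. By (3.6), $U=qG/(1-q^2)$. For large $d$, the coefficients $U_d$ therefore alternate between the two values $\frac12(G(1)\pm G(-1))$. These are nonnegative, so $|G(-1)|\le G(1)$.

By (4.1) and (4.2),

$$G(1)=D^{(1)},\qquad G(-1)=(P-q^n)'(-1)=(-1)^{n-1}(r'_0-r'_1-n).$$

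We conclude that

$$n\le r_0'-r_1'+D^{(1)}. \tag{4.3}$$

For positive mean indices, this inequality was found in [FZ] by a different argument.

Assume now that $r=r_0+r_1<n$. We prove statements 2, 1 and 3 in this order.

*Statement 2.* Suppose that every odd orbit has $\Delta_j\ge1$. Then (4.1) gives $D^{(1)}\le2r_1'+(r_1-r_1')$, and (4.3) gives $n\le r_0'+r_1\le r$. This is a contradiction, so some odd orbit has $0<\Delta_j<1$.

*Statement 1.* By statement 2 and Lemma 4.1, $r_1\ge2$. By (4.1), $D^{(1)}\ge1$ and $D^{(0)}\ge2$. So $r_0\ne0$, and Lemma 4.1 excludes $r_0=1$. Hence $r_0\ge2$ and $r\ge4$.

*Statement 3.* Suppose that $M_d=0$ for some $d=k+1\ge1$. If $d\ge n$, then $d\equiv n\pmod2$ by (3.6), and so $D^{(1)}=M_d=0$. This is impossible by statement 2 and (4.1).

Let $d<n$. By monotonicity, $M_d=M_{d-2}=\dots=0$. Then (3.6) gives $U_e=0$ for all $e\le d$, and hence $M_e=0$ for all $e\le d$. So all exponents of $P$ are at least $1$. By (4.2), $D^{(1)}\le r_1'$, and (4.3) gives $n\le r_0'\le r$, a contradiction.

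Statement 1 shows that $r\ge\min\{n,4\}$ in all cases. ∎

Corollary 1.1 is the case $n=3,4$.

## 5. Appendix. Quoted results

**Theorem 5.1** ([LZ, Theorem 2.1 and Corollary 2.1]; [Lo, Chapter 9 and Theorem 10.1.2]). *Let $\gamma$ be a path in $\mathrm{Sp}(2n)$ from the identity to $M$, with mean index $\hat i$, and let $S_M^\pm$ be the splitting numbers of $M$. List the numbers $\theta\in(0,1)$ as $\theta_1,\dots,\theta_h$, each repeated $S_M^-(e^{2\pi\sqrt{-1}\theta})$ times. Then*

$$\hat i-2\sum_\alpha\theta_\alpha=i(\gamma,1)+S_M^+(1)-h,\qquad i(\gamma,m)=m\hat i-S^+_M(1)+\sum_\alpha\chi(m\theta_\alpha),$$

$$m\hat i-n\le i(\gamma,m)\le m\hat i+n-\nu(\gamma,m).$$

*The splitting numbers are nonnegative integers. They vanish off the spectrum, are invariant under conjugation, and are additive under symplectic direct sums. The identity $I_2$ of the plane has $S^+_{I_2}(1)=1$.*

**Theorem 5.2** ([CZ]; [Lo, Theorem 6.1.1]). *At a critical point of the saddle point reduction to $E_N$, the Morse index is $\frac12\dim E_N+i(\gamma,1)$ and the nullity is $\nu(\gamma,1)$. Here $\gamma$ is the fundamental solution of the linearized system along the corresponding $1$-periodic solution.*

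**Theorem 5.3** (Smith–Borel; see [Br, Theorem VII.1.6]). *Let $G=\mathbf Z_p$ act smoothly on a finite-dimensional manifold $X$, and trivially on $H_*(X;\mathbf F_p)$. Suppose this homology has finite total dimension. Then*

$$\dim H_*(X^G;\mathbf F_p)\le\dim H_*(X;\mathbf F_p).$$

*Equality holds if and only if $H_*(X;\mathbf F_p)\to H_*(X\times_GEG;\mathbf F_p)$ is injective.*

In Theorem 2.1 the action on homology is trivial because it extends to the circle.
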